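\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\pv}{pv}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title[The Muskat equation with supercritical data]{On the Cauchy problem for the Muskat equation with supercritical initial data}
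\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Cauchy problem for the two-dimensional Muskat equation below the critical regularity. The initial interface is assumed to be close to a monotone graph on each small interval, which is automatic in $H^{3/2}$. In this class, local well-posedness holds for all data with modulus of continuity $O(\omega)$ if and only if $\int_0^1 h\,\omega(h)^{-3}dh=\infty$. The sharp H\"older exponent is therefore $2/3$. If the assumption holds on all intervals, the solution is global and the initial interface may have jumps.
\end{abstract}

\maketitle

\section{Introduction}

The Muskat equation governs the interface between two fluids of different densities in a porous medium. It is a nonlocal parabolic equation whose diffusion degenerates where the interface is steep, and most of its theory deals with Lipschitz graphs. Alazard and Nguyen were the first to allow infinite slopes~\cite{AN1}, and they later reached the critical space $H^{3/2}(\R)$~\cite{AN3}. In that space the singularities of the slope are at most logarithmic.

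The purpose of this paper is to find out how singular the slope can be. Scaling suggests that one cannot go much beyond $H^{3/2}(\R)$. However, a critical norm measures two things at once, the oscillation of the interface and its steepness. We show that only the first one has to be controlled at the critical level. The slope may blow up like $|x|^{-1/3}$, and this power is the best possible.

\subsection{The Muskat equation}
Let two fluids with the same viscosity fill the plane, the heavier one lying below the graph $\Sigma(t)=\{y=f(t,x)\}$. C\'ordoba and Gancedo~\cite{CG} reduced Darcy's law to an equation for $f$. In suitable units it is
\begin{equation}\label{M}
\partial_tf=\frac1\pi\pv\int_\R\frac{\partial_x\Delta_\alpha f}{1+(\Delta_\alpha f)^2}\,d\alpha,
\qquad \Delta_\alpha f(x)=\frac{f(x)-f(x-\alpha)}{\alpha}.
\end{equation}
It is invariant under $f\mapsto\lambda^{-1}f(\lambda t,\lambda x)$, and under $f\mapsto-f$ and $x\mapsto-x$.

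Local well-posedness in subcritical Sobolev spaces is proved in~\cite{CG,CGSV,Matioc,AL,NP}. Small data give global solutions~\cite{CCGS,CGSV,CL,HQN}, whereas some large smooth graphs turn over in finite time, as shown by Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez~\cite{CCFGL}.

Several critical classes of Lipschitz data have been treated: $H^{3/2}\cap W^{1,\infty}$ in~\cite{AN2}, $C^1$ data in~\cite{CNX}, small corners in~\cite{GGHP}, and recently $B^{1+1/p}_{p,1}$ in~\cite{AMW}. Deng, Lei and Lin~\cite{DLL} constructed global weak solutions for monotone Lipschitz data. Cameron~\cite{Cameron} obtained global classical solutions for Lipschitz data with $(\sup f_0')(\sup(-f_0'))<1$. Xu, Cameron, Chen, Hu and Nguyen~\cite{XCCHN} proved local well-posedness under a localized form of this condition. The estimates in these three papers depend on the Lipschitz norm.

For non-Lipschitz data, Alazard and Nguyen~\cite{AN1} considered the space $\mathcal H^{3/2,1/3}$ of functions such that $(1+|\xi|)^{3/2}\log(4+|\xi|)^{1/3}\hat f_0\in L^2$. They proved local well-posedness, and global well-posedness for small data. In~\cite{AN3} they removed the logarithm. In all these results the data have at least critical regularity.

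\subsection{Almost monotone graphs}
We measure oscillation by a scale invariant quantity which ignores steepness. It is modeled on the numbers of Jones~\cite{Jones}, with monotone graphs in place of lines.

\begin{definition}
For $f\colon\R\to\R$ and $L\in(0,\infty]$, set
\[
\beta_L(f)=\sup\Big\{\frac{\dist\big(f(b),[f(a),f(c)]\big)}{c-a}\;:\;a<b<c\le a+L\Big\},
\]
where $[p,q]$ is the segment with endpoints $p$ and $q$. Set also
\[
\omega_f(h)=\sup_{|a-b|\le h}|f(a)-f(b)|.
\]
\end{definition}

If $f$ is continuous, $\beta_L(f)$ is the largest ratio of height to width among the bumps and hollows cut off by horizontal chords of length at most $L$.

\begin{remark}\label{R:beta}
$(i)$ One has $\beta_\infty(f)\le\eps$ as soon as $f(x)+\eps x$ is nondecreasing. So $\beta_L$ does not see large slopes or jumps.

$(ii)$ Let $f$ be continuous. Taking a second difference at the point of $[a,c]$ where $f$ is farthest from its chord, we get
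\[
\beta_L(f)\le\sup_{x\in\R,\ 0<h\le L}\frac{|f(x+h)+f(x-h)-2f(x)|}{h}\le C\|f\|_{\dot H^{3/2}}.
\]
The middle term is a semi-norm. By density of smooth functions, $\beta_L(f)\to0$ as $L\to0$, uniformly on compact subsets of $H^{3/2}(\R)$. Likewise $\beta_L(f)\to0$ if $f'$ is uniformly continuous.
\end{remark}

\subsection{Main results}
By a \emph{regular solution} on $[0,T]$ we mean a function
\[
f\in C^0([0,T];L^2(\R))\cap C^1((0,T];H^\infty(\R))
\]
which satisfies~\eqref{M} for $t>0$. The three theorems below hold with suitable absolute constants $0<\eps_0<\eps_1$ and $C_*$.

\begin{theorem}[local well-posedness]\label{T1}
Let $f_0\in L^2(\R)$ be such that $\beta_L(f_0)\le\eps_0$ for some $L>0$, and
\begin{equation}\label{osgood}
\int_0^1\frac{h\,dh}{\omega_{f_0}(h)^3}=+\infty .
\end{equation}
Then there is $T>0$ such that~\eqref{M} has a unique regular solution on $[0,T]$ with $f(0)=f_0$ and
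\begin{equation}\label{class}
\sup_{0<t\le T}\beta_{L'}(f(t))\le\eps_1\quad\text{for some }L'>0 .
\end{equation}
Its curvature and its slope satisfy
\begin{equation}\label{bounds}
\frac{|f_{xx}|}{(1+f_x^2)^{3/2}}\le\frac{C_*}{t},\qquad
|f_x|\le C_*\Big(1+\frac{\sup|f_0|}{t}\Big).
\end{equation}
\end{theorem}

\begin{remark}
Condition~\eqref{osgood} holds if $f_0\in C^{2/3}(\R)$, and in particular if $f_0'\in L^3(\R)$. By Remark~\ref{R:beta}, the theorem applies to every $f_0\in H^{3/2}(\R)$. The solution is then the one of~\cite{AN1,AN3}, see Remark~\ref{R:AN}. It also applies to $\chi(x)\sign(x)|x|^{2/3}$, where $\chi\in C_c^\infty(\R)$ and $\chi(0)\ne0$. This function is not even in $H^{7/6}(\R)$.
\end{remark}

When all scales are controlled, no continuity is needed.

\begin{theorem}[global well-posedness]\label{T2}
Let $f_0\in L^2(\R)$ be such that $\beta_\infty(f_0)\le\eps_0$. Then~\eqref{M} has a unique regular solution on $[0,+\infty)$ with $f(0)=f_0$ and $\sup_{t>0}\beta_\infty(f(t))\le\eps_1$. It satisfies~\eqref{bounds} for all $t>0$.
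\end{theorem}

This covers the small data of~\cite{AN1,AN3}. It also covers data with arbitrarily large jumps, such as $(A-\eps_0x)_+\mathbf 1_{x>0}$. Our last result shows that~\eqref{osgood} cannot be weakened in Theorem~\ref{T1}.

\begin{theorem}[optimality]\label{T3}
Let $\omega$ be a continuous, strictly increasing, concave function with $\omega(0)=0$ and $\int_0^1h\,\omega(h)^{-3}dh<\infty$. There is a compactly supported function $f_0$, smooth outside the origin, with $\omega_{f_0}\le C\omega$ and $\lim_{L\to0}\beta_L(f_0)=0$, such that:

$i)$ if $F_j\in H^\infty(\R)$, $F_j\to f_0$ in $L^2(\R)$ and $\sup_j\beta_L(F_j)\le\eps_1$ for some $L>0$, then the lifespan of the smooth solution with data $F_j$ tends to $0$;

$ii)$ for no $T>0$ is there a regular solution satisfying $f(0)=f_0$ and~\eqref{class}.
\end{theorem}

\begin{remark}
$(i)$ Statement $i)$ applies to the mollifications of $f_0$. The H\"older class $C^\gamma$ is thus admissible exactly when $\gamma\ge2/3$, and the modulus $h^{2/3}\log(1/h)^a$ exactly when $a\le1/3$.

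$(ii)$ We do not prove uniqueness among regular solutions which violate~\eqref{class}. Also, $\eps_0$ is small and not explicit, so the corners of moderate size allowed in~\cite{Cameron,XCCHN} at local extrema are not covered. Some restriction on $\beta_\infty(f_0)$ is necessary in Theorem~\ref{T2}, since smooth solutions can break down.
\end{remark}

\subsection{Strategy of the proof and plan of the paper}
We treat the interface as a curve, and we prove estimates which do not involve its slope. At time $t$, the scales much larger than $t$ have hardly moved. At scales comparable with $t$, a maximum principle shows that the curve is still almost monotone, provided that its curvature is $O(1/t)$ (\S\ref{S:mono}). Conversely, an almost monotone solution has curvature $O(1/t)$, with an absolute constant (\S\ref{S:curv}). The two facts close a continuity argument. This division of scales is in the spirit of the work of Hershkovits~\cite{Hersh} on mean curvature flow. The curvature estimate uses the two-point method of Kiselev, Nazarov and Volberg~\cite{KNV}, brought to the Muskat equation by Cameron~\cite{Cameron}, and a nonlinear maximum principle in the sense of~\cite{CV,CGSV}. The difficulty here is to gain something near vertical tangents, where the diffusion vanishes.

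It remains to keep the tangent away from the vertical. At a point $x$ where the tangent is vertical, it rotates at a rate proportional to
\[
\int_\R\frac{h\,(f(x+h)-f(x))}{\big(h^2+(f(x+h)-f(x))^2\big)^2}\,dh .
\]
This is the integral used in~\cite{CCFGL} to produce turning. The small values of $h$ contribute with the stabilizing sign, and~\eqref{osgood} says that their contribution is infinite. This is made precise in \S\ref{S:steep}.

For uniqueness, we show in \S\ref{S:lin} that the linearized flow loses only a small power of $t$ in a weighted $L^2$ norm. Its kernel is not positive. We control the negative part by integrating over the lines which meet the graph.

Theorems~\ref{T1} and~\ref{T2} are proved in \S\S\ref{S:unif}--\ref{S:exist}, and Theorem~\ref{T3} in \S\ref{S:opt}.

\subsection*{Notations}
\begin{itemize}
\item We identify $\R^2$ with $\mathbb C$, and $D(z,R)$ is the closed disc.
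\item The slope, the tangent angle and the curvature are $u=f_x$, $\theta=\arctan u$ and $\kappa=u_x(1+u^2)^{-3/2}$. Arclength is denoted by $\sigma$.
\item For two points $z=(x,y)$ and $z'=(x',y')$ of the graph, we set
\[
h=x'-x,\quad Y=y'-y,\quad r=|z'-z|,\quad s=\frac Yh,\quad\phi=\arctan s,\quad\psi=\phi-\theta(z).
\]
Functions are evaluated at $x$ unless otherwise stated, and $\tilde g=g(x')$.
\item $w(x)=(1+x^2)^{-1}$ and $\|g\|_w^2=\int wg^2dx$. Note that $|w_x|\le w$, $|w_{xx}|\les w$ and $w*w\les w$.
\item $\varphi_\delta$ is a standard nonnegative mollifier supported in $[-\delta,\delta]$.
\item The constants $c$, $C$, and those implicit in $\les$, are absolute unless otherwise stated. We use the convention $1/\infty=0$.
\end{itemize}

\section{Geometry and maximum principles in the Muskat problem}

\subsection{Almost monotone functions}
The definition of $\beta_L$ gives
\begin{equation}\label{lip}
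\beta_L(f+g)\le\beta_L(f)+\|g_x\|_{L^\infty}.
\end{equation}
We say that a smooth function is \emph{$(\eta,\ell)$-monotone} if, on each interval of length $\ell$, either $u\ge-\eta$ everywhere or $u\le\eta$ everywhere. This implies $\beta_\ell(f)\le\eta$.

\begin{lemma}\label{L:beta}
Assume that $\beta=\beta_L(f)\le1/2$, and let $I$ be a compact interval with $|I|\le L$.

$i)$ Up to changing $f$ into $-f$, we have $f(a)-f(b)\le2\beta|I|$ for all $a<b$ in $I$.

$ii)$ If $\delta\le L/3$, then $\beta_{L/3}(f*\varphi_\delta)\les\beta$.

$iii)$ If $I$ is divided into $2^k$ equal intervals $I_j$, then
\[
\textstyle\sum_j\osc_{I_j}f\le\osc_If+(k+1)|I| .
\]

$iv)$ For any function $g$ and any $0<d\le L/2$,
\[
\sup|f-g|\le\omega_g(d)+d+d^{-1/2}\|f-g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
$i)$ Let $I=[p,q]$ with $f(p)\le f(q)$. Then $f(p)\le f(b)+\beta|I|$ and $f(a)\le\max\{f(p),f(b)\}+\beta|I|$.

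$ii)$ Let $|I|\le L/3$. By $i)$, on the $\delta$-neighborhood of $I$, $f$ is the sum of a monotone function and of a function $e$ with $|e|\le2\beta(|I|+2\delta)$. Mollification preserves monotonicity, and
\[
\osc_I(e*\varphi_\delta)\les\beta(|I|+2\delta)\min\{1,|I|/\delta\}\les\beta|I|.
\]

$iii)$ At each bisection, the sum of the absolute increments of $f$ grows by at most $2\beta|I|$. On $I_j$, the oscillation exceeds the absolute increment by at most $2\beta|I_j|$.

$iv)$ Given $x$, choose $a\in(x-d,x)$ and $c\in(x,x+d)$ at which $|f-g|\le d^{-1/2}\|f-g\|_{L^2}$. Then $f(x)$ is within $d$ of $[f(a),f(c)]$.
\end{proof}

By $iv)$ with $g=0$, the data in Theorems~\ref{T1} and~\ref{T2} are bounded. If $|f|\le B$ and $\beta_L(f)\le1/2$, then $iii)$ gives, for $0<\delta\le1$,
\begin{equation}\label{osc}
\int w(x)\big(\osc_{[x-\delta,x+\delta]}f\big)^2dx\le C(B,L)\,\delta\log(2/\delta)\le C(B,L)\,\delta^{2/3}.
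\end{equation}

\subsection{Smooth solutions}
We use the following known facts. For $F\in H^\infty(\R)$, equation~\eqref{M} has a unique maximal solution $t\mapsto S_tF$ in $C^1([0,T^*);H^\infty(\R))$, with lifespan $T^*>0$ (see~\cite{CG} and~\cite[Theorems 1.1 and 1.2]{CGSV}). Its $L^\infty$ and $L^2$ norms are nonincreasing~\cite{CG2,CCGS}. We call these solutions, and their translates in time, \emph{smooth solutions}.

Since $\int\partial_{x'}\phi\,dx'=0$, equation~\eqref{M} can be written
\begin{equation}\label{Mphi}
\partial_tf=\frac1\pi\partial_x\pv\int\phi\,dx'=\frac1\pi\pv\int\frac{Y-uh}{r^2}\,dx'.
\end{equation}
The difference $g=f_1-f_2$ of two smooth solutions therefore satisfies
\begin{equation}\label{diff}
\partial_tg=\int_0^1\cL_{f_2+\lambda g}\,g\,d\lambda,\qquad
\cL_fg=\frac1\pi\partial_x\pv\int\frac{h}{r^2}(\tilde g-g)\,dx'.
\end{equation}
Expanding the derivative, we find
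\begin{equation}\label{carre}
2g\cL_fg=\cL_f(g^2)-\frac1\pi\int\cK\,(\tilde g-g)^2dx',\qquad
\cK=\frac{h^2-Y^2+2uhY}{r^4}=\frac{\cos(\phi+\psi)}{r^2\cos\theta}.
\end{equation}

\begin{lemma}\label{L:smooth}
Let $f$ be a smooth solution on $[0,T)$ with $\|f\|_{L^2}+\|f\|_{W^{2,\infty}}\le A$. Then, for every integer $k\ge1$,
\[
\|f(t)\|_{H^k}\le C(A,k)\big(1+\min\{t^{-k},\|f(0)\|_{H^k}\}\big).
\]
In particular $f$ extends beyond $T$ if $T<\infty$. The difference $g$ of two such solutions satisfies $\|g(t)\|_{L^2}\le e^{C(A)t}\|g(0)\|_{L^2}$.
\end{lemma}

\begin{proof}
Here the constants depend on $A$ and $k$. We have $|\cK|\le C/h^2$, and $\cK\ge c/h^2$ for $|h|\le c$. Hence~\eqref{carre} gives
\[
\int g\,\cL_fg\,dx\le-c\|g\|_{\dot H^{1/2}}^2+C\|g\|_{L^2}^2,
\]
which proves the last assertion. Next, set $a=\Delta_\alpha f$. Then $\partial_t\partial_x^kf-\cL_f\partial_x^kf$ is a sum of terms $\int G(a)\,\partial_x^{k_1}a\cdots\partial_x^{k_j}a\,d\alpha$, with $G$ bounded, $j\ge2$, $k_i\ge1$ and $\sum k_i=k+1$. By the Gagliardo--Nirenberg inequality, their $L^2$ norms are at most
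\[
C\int\|a_x\|_{L^\infty}\|a\|_{H^k}\,d\alpha\le C\|f\|_{H^{k+1/2}}\int\frac{d\alpha}{(1+|\alpha|)|\alpha|^{1/2}} .
\]
Interpolating with the $L^2$ bound, we see that $E=\|f\|^2_{\dot H^k}$ satisfies $E'\le C-cE^{1+1/(2k)}$. The result follows.
\end{proof}

\subsection{The motion of the interface}
As in~\cite{CGSV}, we read~\eqref{Mphi} as a transport equation: $\partial_tf=W_2-uW_1$, where
\[
W(z)=\frac1\pi\pv\int\frac{z'-z}{r^2}\,dx'.
\]
The trajectories of $W$ will be called \emph{particles}. They stay on the graph and keep their order. We write $D_t$ for the derivative along particles.

\begin{lemma}\label{L:formulas}
Write $e^{-i\theta}(z'-z)=a+ib$, and let $k=2b/r^2$ be the curvature of the circle through $z'$ which is tangent to the graph at $z$. For a smooth solution,
\begin{gather}
D_t\theta=\frac1\pi\pv\int\frac{\sin2\psi}{r^2}\,dx',\qquad
D_tu=\frac2\pi\pv\int\frac{(Y-uh)(h+uY)}{r^4}\,dx',\label{Dtheta}\\
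D_t\kappa=\frac1\pi\pv\int\Big(\frac{3(k-\kappa)\cos2\psi}{r^2}+\frac{k^3}{2}\Big)dx'.\label{Dkappa}
\end{gather}
\end{lemma}

\begin{proof}
The function $\phi$ is smooth in $(x,x')$. With $Z=z'-z$ and $z_x=1+iu$, we have $\partial_x\phi=-\IM(z_x/Z)$, so that
\[
\partial_x^2\phi=-\IM\Big(\frac{iu_x}{Z}+\frac{z_x^2}{Z^2}\Big),\qquad
\partial_x^3\phi=-\IM\Big(\frac{iu_{xx}}{Z}+\frac{3iu_xz_x}{Z^2}+\frac{2z_x^3}{Z^3}\Big).
\]
In both cases the first term gives the transport by $W_1$. This proves~\eqref{Dtheta}. Since $D_t\kappa=|z_x|^{-3}D_tu_x-3\kappa uD_t\theta$, we also get
\[
D_t\kappa=-\frac1\pi\pv\int\big(3\kappa\RE(a+ib)^{-2}+2\IM(a+ib)^{-3}\big)dx',
\]
which is~\eqref{Dkappa} because $a^2-b^2=r^2\cos2\psi$.
\end{proof}

The set $\{r\le R\}$ has measure at most $2R$ for $dx'$. Hence, whatever the slope,
\[
\int_{R_1\le r\le R_2}\frac{dx'}{r}\les1+\log\frac{R_2}{R_1},\qquad
\int_{r\ge R}\frac{dx'}{r^p}\le C_pR^{1-p}\quad(p>1).
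\]
We shall use these bounds without further mention.

\begin{lemma}\label{L:chord}
Assume that $\theta$ oscillates by at most $1/4$ on each arc of length $\lambda$. If $z$ and $z'$ are joined by an arc of length $\sigma$, then $r\ge\frac12\min\{\sigma,\lambda\}$.
\end{lemma}

\begin{proof}
If $\theta$ oscillates by at most $2\pi/3$ on the arc, then $r\ge\sigma/2$. Otherwise $\sigma>\lambda$ and $\theta$ vanishes at some point of the arc. A subarc of length $\lambda$ containing this point has width at least $\lambda/2$.
\end{proof}

If $|\kappa|\le\Lambda$, the lemma applies with $\lambda=1/(4\Lambda)$, and it gives
\begin{equation}\label{angle}
|\theta(z')-\theta(z)|+|\psi|\les\min\{1,\Lambda\sigma\}\les\Lambda r .
\end{equation}

\begin{lemma}\label{L:vel}
$i)$ If $|\kappa|\le\Lambda$ and $|f|\le B$, then $|W|\les\log(2+\Lambda B)$ and
\[
\Big|\pv\int_{r\le\varrho}\frac{z'-z}{r^2}dx'\Big|\les\log(1+\Lambda\varrho),\qquad
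|W(z_1)-W(z_2)|\les\log(2+\Lambda|z_1-z_2|).
\]

$ii)$ Let $f$ be a smooth solution on $[t_0,t]$, with $t_0>0$, $|f|\le B$ and $|\kappa(\tau)|\le N/\tau$ for some $N\ge1$. Each particle moves by at most $Ct\log(2+NB/t)$. If two particles are within a distance $\varrho\ge t$ at some time, then $z_1-z_2$ varies by at most $Ct\log(2N\varrho/t)$ on $[t_0,t]$.
\end{lemma}

\begin{proof}
$i)$ If $\Lambda\varrho\le1/10$, then by Lemma~\ref{L:chord} the set $\{r\le\varrho\}$ is the arc $\{|\sigma|\le\varrho\}$, up to a set of length $O(\Lambda\varrho^2)$ on which $r\ge\varrho/2$. On this arc the integrand is $(e^{i\theta}\cos\theta/\sigma+O(\Lambda))\,d\sigma$. So the truncated integral is $O(\Lambda\varrho)$, and the bound for larger $\varrho$ follows. For the two other estimates, use this bound with $\varrho=B$ or $\varrho=2|z_1-z_2|$, together with
\[
\Big|\frac{z'-z}{r^2}-\frac1h\Big|\le\frac{2B}{h^2},\qquad
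\Big|\frac{z'-z_1}{r_1^2}-\frac{z'-z_2}{r_2^2}\Big|=\frac{|z_1-z_2|}{r_1r_2},\qquad r_j=|z'-z_j| .
\]

$ii)$ Integrate $i)$ in time. The variation $v$ of $z_1-z_2$ satisfies $v\les t\log(2N\varrho/t)+t\log(1+v/t)$, and the last term can be absorbed.
\end{proof}

\subsection{Propagation of monotonicity}\label{S:mono}
Statement $ii)$ below is only needed for Theorem~\ref{T3}.

\begin{proposition}\label{P:mono}
Given $N,K\ge1$ and $\eta\in(0,1)$, the following holds for $R$ large enough. Let $f$ be a smooth solution on $[t_0,t]$, with $t_0>0$ and $|\kappa(\tau)|\le N/\tau$, and let $z_0$ be a particle.

$i)$ Assume that $\beta_{4Rt}(f(t_0))\le R^{-2}$ and that $\beta_{4Rt}(f(\tau))\le1$ for all $\tau$. Then, on $\Sigma(t)\cap D(z_0(t),Kt)$, either $\theta\ge-\eta$ everywhere or $\theta\le\eta$ everywhere.

$ii)$ Assume that $|n\cdot(z-z_0(t_0))|\le4t/R$ on $\Sigma(t_0)\cap D(z_0(t_0),2Rt)$, for some unit vector $n$. Then $|n\cdot e^{i\theta}|\le\eta$ at $z_0(t)$.
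\end{proposition}

\begin{proof}
By scaling, $t=1$. Let $\Gamma$ be the set of particles which lie in $D(z_0,2R)$ at time $t_0$. By Lemma~\ref{L:vel} they move by $O(\log R)$ relative to $z_0$. So they stay in $D(z_0,3R)$, and likewise the other particles never enter $D(z_0,3R/2)$.

$i)$ Consider the pairs $z_1,z_2\in\Gamma$ with $x_1\le x_2$. By Lemma~\ref{L:beta} we may assume that $y_1-y_2\le8/R$ at time $t_0$ for all such pairs. Then $y_1-y_2\le R^{1/4}$ at all times. We claim that
\begin{equation}\label{barrier}
y_1-y_2<\Phi:=R^{-3/2}\big(|z_1-z_0|^2+|z_2-z_0|^2\big)+R^{-1/10}(1+\sqrt\tau).
\end{equation}
This implies the result. Indeed, if $\theta<-\eta$ at a point of $D(z_0(1),K)$, then the curvature bound gives a pair in $D(z_0(1),K+1)$ with $y_1-y_2\ge c\eta^2/N>\Phi$.

Suppose that equality occurs in~\eqref{barrier} for the first time at $\tau>t_0$. Set $q=y_1-y_2\ge R^{-1/10}$ and $\delta=4R^{-1/2}$. Since $\Phi\le R^{1/4}$, we have $|z_j-z_0|\le R^{7/8}$. Comparing with the other pairs, we get for $z'\in\Gamma$
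\begin{equation}\label{touch}
y'-y_1\le\delta r_1\quad\text{if }x'\le x_2,\qquad y_2-y'\le\delta r_2\quad\text{if }x'\ge x_1 .
\end{equation}
We have to estimate
\[
\pi D_t(y_1-y_2)=\pv\int J\,dx',\qquad J=\frac{y'-y_1}{r_1^2}+\frac{y_2-y'}{r_2^2}.
\]
The complement of $\Gamma$ contributes $O(R^{-1/8})$, since $|J|\le|z_1-z_2|/(r_1r_2)$. Let $\varrho=\tau/(NR)$. By Lemma~\ref{L:vel}, the discs $D(z_j,\varrho)$ contribute $O(1/R+\varrho/q)=O(R^{-1/8})$. Let $\Gamma'$ be the rest of $\Gamma$.

Call a point of the graph \emph{bad} if $x'<x_1$ and $y'<y_2$, or if $x'>x_2$ and $y'>y_1$. At the other points of $\Gamma'$ both inequalities in~\eqref{touch} hold, and so
\begin{equation}\label{good}
J\le\frac\delta{r_1}+\frac\delta{r_2}-\frac{q}{\max\{r_1,r_2\}^2}.
\end{equation}
The first two terms contribute at most $C\delta\log(NR/\tau)$. At a bad point, set $X=\max_j|x'-x_j|$ and $V=\min_j|y'-y_j|$. Since the derivative of $v/(1+v^2)$ is at least $-1/8$,
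\[
J\le\frac{V}{X^2+V^2}-\frac{V+q}{X^2+(V+q)^2}\le\frac{q}{8X^2}.
\]
Thus the bad points contribute at most $q/(4X_*)$, where $X_*$ is the infimum of $X$ over all of them. If $X_*\ge R^{1/2}$, this is at most $R^{-1/4}$.

If $X_*<R^{1/2}$, assume by symmetry that the infimum comes from the left. The interval $I=[x_2-X_*,x_2]$ contains $x_1$ and carries no bad point, and $f=y_2$ at both its ends. As $\beta_{4R}(f)\le1$, we have $|f-y_2|\le X_*$ on $I$. In particular $q\le X_*$, and the arc over $I$ lies in $\Gamma$. On this arc $|y'-y_1|\le\max\{X_*,q+\delta r_2\}$, hence $r_1^2,r_2^2\le3X_*^2$. The last term in~\eqref{good} then contributes at most
\[
-\frac{q(X_*-4\varrho)}{3X_*^2}\le-\frac q{4X_*},
\]
which cancels the contribution of the bad points.

In all cases, using Lemma~\ref{L:vel} to differentiate $\Phi$, we find
\[
D_t(y_1-y_2-\Phi)\le CR^{-1/8}+CR^{-1/2}\log\frac{NR}\tau-\frac{R^{-1/10}}{2\sqrt\tau}<0 .
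\]
This contradicts the definition of $\tau$.

$ii)$ Repeat the argument with $n\cdot z$ in place of $y$, and with all pairs of $\Gamma$ regardless of their order. Both inequalities in~\eqref{touch} now hold on the whole of $\Gamma$, so no bad points have to be considered.
\end{proof}

\subsection{A curvature estimate independent of the slope}\label{S:curv}
Set $\eta_0=10^{-4}$. We first treat curves which are already flat at some scale.

\begin{lemma}\label{L:curv}
There is $C_0\ge1$ with the following property. Assume that $|\theta(z)-\theta(z')|\le\eta_0$ whenever $r\le\lambda$, and that $\lambda\|\kappa\|_{L^\infty}\ge C_0$. Then $D_t|\kappa|\le-\eta_0\kappa^2$ at every point where $|\kappa|$ is maximal.
\end{lemma}

\begin{proof}
By scaling and symmetry, $\kappa(z)=\|\kappa\|_{L^\infty}=1$ and $\theta(z)\le0$. Measure $\sigma$ from $z$, and set $\gamma(\sigma)=\theta(z')-\theta(z)$. By Lemma~\ref{L:chord}, the region $|\sigma|\ge\lambda$ contributes at most $C/\lambda$ to the integral in~\eqref{Dkappa}.

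The arc $|\sigma|\le\lambda$ is a graph $b(a)$, along which $|d(\sin\gamma)/da|\le1$. Hence it does not enter the osculating disc at $z$, that is, $k\le1$. Moreover $|\psi|\le\eta_0$ on this arc. Where $k>9/10$, we have $r\le3\eta_0$ and the integrand is at most $1/2$. These points contribute at most $3\eta_0$. Where $k\le9/10$, the integrand is at most $-1/(10r^2)$, because $k^3/2=2k\sin^2\psi/r^2$.

Since $k\to1$ as $\sigma\to0$, there is a largest $\sigma_1\in(0,\lambda]$ at which $k\ge9/10$, and $\sigma_1\le4\eta_0$. We claim that $\gamma(\sigma_1)\ge\sigma_1/3$. Otherwise $\gamma(\sigma)\le\min\{\sigma,\frac43\sigma_1-\sigma\}$ on $[0,\sigma_1]$. This gives $b(\sigma_1)\le\frac7{18}\sigma_1^2$ and $k(\sigma_1)\le\frac79(\cos\eta_0)^{-2}<\frac9{10}$, a contradiction.

On $[\sigma_1,\frac76\sigma_1]$ we thus have $-\pi/2+\sigma_1/6\le\theta(z')\le\eta_0$, so that $dx'\ge\frac1{12}\sigma_1d\sigma$. This arc contributes at most $-1/980$. Altogether $\pi D_t\kappa\le-10^{-3}+3\eta_0+C/\lambda$.
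\end{proof}

The next lemma produces flatness out of monotonicity.

\begin{lemma}\label{L:two}
The following holds for all $\nu>0$ small enough. Assume that $|\theta(z)-\theta(z')|\le H|z-z'|^\nu$ for all $z,z'$, and that
\[
\theta(z_1)-\theta(z_2)=H\xi^\nu\ge\eta_0/2,\qquad\xi=|z_1-z_2| .
\]
Assume also that $\theta\ge-\nu^2$ on the arc $\Gamma=\{|x-x_1|\le\xi/\nu\}$. Then, $H$ being kept constant,
\[
D_t\big(\theta(z_1)-\theta(z_2)-H|z_1-z_2|^\nu\big)\le-\nu/\xi .
\]
\end{lemma}

\begin{proof}
By scaling, $\xi=1$, so that $\eta_0/2\le H\le\pi/2+\nu^2$. Every subarc of $\Gamma$ is at most twice as long as its chord. Let $\theta_j=\theta(z_j)$, and let $r_j$ and $\phi_j$ be the length and the angle of the chord from $z_j$ to $z'$. Set
\begin{alignat*}{3}
\gamma_1&=\theta_1-\theta(z'),\quad&\psi_1&=\theta_1-\phi_1,\quad&P_1&=\nu H(z_1-z_2),\\
\gamma_2&=\theta(z')-\theta_2,&\psi_2&=\phi_2-\theta_2,&P_2&=-P_1 .
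\end{alignat*}
By~\eqref{Dtheta}, we have to show that
\begin{equation}\label{goal}
\pv\int\Big(\frac{E_1}{r_1^2}+\frac{E_2}{r_2^2}\Big)dx'\ge\pi\nu,\qquad E_j=\sin2\psi_j+P_j\cdot(z'-z_j).
\end{equation}
The H\"older bound gives $\gamma_j\le Hr_j^\nu$ and $\gamma_j\ge-H(r_{3-j}^\nu-1)$. By concavity,
\begin{equation}\label{gam}
\gamma_j\ge-P_j\cdot(z'-z_j)-\nu r_j^2,\qquad\gamma_j\ge-4\nu\sqrt{r_j}.
\end{equation}
Note that $\psi_j$ lies between the extreme values of $\gamma_j$ on the arc from $z_j$ to $z'$, and that $r_j\sin\psi_j$ is the integral of $\sin\gamma_j\,d\sigma$ over this arc.

\smallskip
\emph{Step 1: $E_j\ge-C\nu r_j^2$ when $r_j\le1/8$.} On the arc from $z_j$ to $z'$ we have $\gamma_j\le4^{-\nu}H\le\pi/2-\nu$. Hence $\psi_j\le\pi/2-\nu$. If $\psi_j\ge4\nu r_j$, then $\sin2\psi_j\ge4\nu r_j$ and $E_j\ge0$.

Assume that $\psi_j<4\nu r_j$, and let $\sigma$ be the length of the arc. Then $\int\sin\gamma_j\le4\nu\sigma^2$, while $\gamma_j\ge-C\nu\sigma$. Therefore $\int|\gamma_j|\les\nu\sigma^2$. Let $e$ be the unit tangent at $z_j$ pointing into the arc. The point at arclength $\sigma'\le\sigma$ is $z_j+\sigma'e+O(\nu\sigma^2)$, and at this point~\eqref{gam} gives $\sin\gamma_j\ge-\sigma'P_j\cdot e-C\nu\sigma^2$. We integrate in $\sigma'$, and we use $|\psi_j|\les\nu\sigma$ and $r_j=\sigma+O(\nu\sigma^2)$. This yields
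\[
\sin2\psi_j\ge-\sigma P_j\cdot e-C\nu\sigma^2\ge-P_j\cdot(z'-z_j)-C\nu r_j^2 .
\]

\emph{Step 2: the total loss is $O(\nu)$.} On $\Gamma$ we have $-C\nu\sqrt{r_j}\le\psi_j\le\pi/2+\nu^2$. So $\sin2\psi_j\ge-C\nu\sqrt{r_j}$ if $r_j\ge1/8$. With Step 1, we get $E_j/r_j^2\ge-C\nu$ on $\{r_1\le3\}$ for $j=1,2$. On $\{r_1\ge3\}$, the terms of~\eqref{goal} containing $P_1$ and $P_2$ add up to $O(\nu/r_1^2)$. The complement of $\Gamma$ contributes $O(\nu)$. Consequently, for any subarc $\Gamma_0$ of the arc from $z_1$ to $z_2$, and for either value of $j$, the integral in~\eqref{goal} is at least
\[
G-C\nu,\qquad G=\int_{\Gamma_0}\frac{E_j}{r_j^2}\,dx'.
\]

\emph{Step 3: one can achieve $G\ge c\nu^{2/3}$.} Set $\delta=\nu^{1/3}$. Move from $z_j$ toward $z_{3-j}$, and suppose that $\psi_j$ reaches a value $\alpha\in[\delta,1/2]$, for the first time at a point where $r_j=\varrho\le2$. Let $\Gamma_0$ be the subarc ending at this point and starting at the last previous point where $r_j\sin\psi_j=\frac12\varrho\sin\alpha$. On $\Gamma_0$ we have $r_j\le2\varrho$ and $c\alpha\le\psi_j\le\alpha$, hence $E_j\ge c\alpha$. Thus
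\begin{equation}\label{gain}
G\ge\frac{c\alpha}{\varrho^2}\int_{\Gamma_0}\cos\theta\,d\sigma,\qquad\int_{\Gamma_0}\sin\gamma_j\,d\sigma=\frac12\varrho\sin\alpha .
\end{equation}

If $\psi_1(z_2)\ge\delta$, we take $j=1$ and $\alpha=\delta$. Since $\theta_1<\pi/2$, we have $\sin\gamma_1\le2\cos\theta$ on $\Gamma$. So~\eqref{gain} gives $G\ge c\delta^2$.

If $\psi_1(z_2)<\delta$, then $\int\sin\gamma_1\,d\sigma\le\delta$ on the arc from $z_1$ to $z_2$. Since $-C\nu\le\gamma_1\le2\pi/3$ there, we get $\int|\gamma_1|\,d\sigma\les\delta$. Hence the chord of the subarc of length $C\delta$ starting from $z_2$ has an angle within $\eta_0/4$ of $\theta_1$, if $C$ is large enough. We may thus take $j=2$ and $\alpha=\eta_0/4$, with $\varrho\les\delta$. On $\Gamma_0$ we have $\theta\le\theta_2+4^{-\nu}H\le\theta_1-\nu H$, and so $\cos\theta\ge c\nu$. The length of $\Gamma_0$ is at least $c\varrho$. Therefore $G\ge c\nu/\delta$.

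In both cases $G\ge c\nu^{2/3}$, which proves~\eqref{goal} for small $\nu$.
\end{proof}

\begin{proposition}\label{P:curv}
There are absolute constants $\nu>0$ and $N\ge1$ with the following property. Let $f$ be a smooth solution on $[t_0,t_1]$, with $t_0>0$ and $|\kappa(t_0)|\le1/t_0$. If $f(t)$ is $(\nu^2,t)$-monotone for all $t$, then $|\kappa(t)|\le N/t$ for all $t$.
\end{proposition}

\begin{proof}
We choose $\nu$ small, then $A$ large, and we set $\lambda(t)=t/A$. We claim that
\[
|\kappa|<C_0/\lambda,\qquad|\theta(z)-\theta(z')|<\eta_0(r/\lambda)^\nu\quad(z\ne z').
\]
This holds at $t_0$ by~\eqref{angle}. The functions $\kappa$ and $|\theta(z)-\theta(z')|r^{-\nu}$ tend to zero at infinity, and the latter also on the diagonal, uniformly in $t$. So if the claim fails, there is a first time at which equality is attained, at some point or at some pair.

If $|\kappa|=C_0/\lambda$ at some point, then Lemma~\ref{L:curv} gives $D_t(|\kappa|-C_0/\lambda)<0$ as soon as $A>1/\eta_0$. This is impossible.

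Assume that $\theta(z_1)-\theta(z_2)=\eta_0(\xi/\lambda)^\nu$, with $\xi=|z_1-z_2|>0$. By~\eqref{angle} we have $(\xi/\lambda)^{1-\nu}\ge c$. Hence $(\xi/\lambda)^\nu\ge1/2$ if $\nu$ is small. Also $\xi\le(\pi/\eta_0)^{1/\nu}\lambda\le\nu t/4$ if $A$ is large. Up to changing $f$ into $-f$ and exchanging the points, Lemma~\ref{L:two} applies. It gives
\[
D_t\big(\theta(z_1)-\theta(z_2)-\eta_0(|z_1-z_2|/\lambda)^\nu\big)\le-\frac\nu\xi+\frac{\pi\nu}t<0,
\]
which is again impossible. We take $N=C_0A$.
\end{proof}

From now on, $\nu$ and $N$ denote these constants.

\subsection{Steep points}\label{S:steep}
Condition~\eqref{osgood} will be used through
\[
\cI_d(f)=\int_d^\infty\frac{h\,dh}{(h+\omega_f(h))^3}\le\frac1d .
\]
Unless $f$ is constant, $\omega_f(h)/h$ is bounded below on $(0,1]$. So~\eqref{osgood} means that $\cI_d(f_0)\to\infty$ as $d\to0$. In this paragraph and the next one, $t>0$ is only a parameter.

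\begin{assumption}\label{A}
Given $K\ge1$, $\eta\in(0,1/2]$ and $L\in(0,\infty]$, set $\ell=Kt$. The function $f\in H^\infty(\R)$ is $(\eta,\ell)$-monotone, and
\[
|\kappa|\le\frac{2N}t,\qquad\beta_L(f)\le\eta,\qquad\cI_{2\ell}(f)\ge\frac1{\eta L}.
\]
\end{assumption}

The last inequality implies $2\ell\le L$, and it is void if $L=\infty$. Define
\[
\mu_\pm(x)=\int_{|h|>\ell}\frac{(s\sign u)_\pm}{(1+s^2)^2}\,\frac{dh}{h^2}.
\]

\begin{lemma}\label{L:steep}
Let Assumption~\ref{A} hold with $\eta$ small enough in terms of $K$, and let $|u(x)|\ge1$.

$i)$ If $0<|h|\le\ell$, then $us>0$. If moreover $u\tilde u\le0$, then $|Y|\ge t/(20N)$.

$ii)$ We have $\mu_+\ge8\mu_-$ and $\mu_+\ge c(K)/(t+\sup|f|)$.
\end{lemma}

\begin{proof}
Here the constants may depend on $K$. By symmetry we assume that $u\ge1$, and we only consider $h>0$, also in the definition of $\mu_\pm$.

On the arc of length $t/(8N)$ starting from $z$ we have $\theta\ge\pi/6$. It ends at some $h_0\le\ell$ with $Y(h_0)\ge t/(16N)$. Moreover
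\begin{equation}\label{three}
Y(h)\le\max\{0,Y(h')\}+\eta h'\qquad\text{for }0<h\le h'\le L .
\end{equation}
Hence $Y\ge t/(20N)$ on $[h_0,2\ell]$. This proves $i)$, and it shows that $s\ge c_1:=1/(40NK)$ on $(0,2\ell]$.

Let $h_1$ be the smallest $h\ge2\ell$ at which $s\le1$. Then $h_1\le2\ell+2\sup|f|$, and $s\ge c_1$ on $(0,h_1]$. By~\eqref{three}, $Y>0$ for $h<\min\{L,c_1h_1/\eta\}$. Therefore
\begin{equation}\label{mu}
\mu_-\le\frac1L+\frac\eta{c_1h_1},\qquad
\mu_+\ge\frac14\int_{2\ell}^{h_1}\frac{h\,dh}{Y^3}\ge\frac14\Big(\frac1{\eta L}-\frac1{h_1}\Big).
\end{equation}
We claim that $\mu_+\ge c/h_1$. If $h_1>L$, this follows from~\eqref{mu}. If $h_1\le L$, then~\eqref{three} gives $c_1\le s\le4$ on $[h_1/2,h_1]$, and the claim follows as well. Now~\eqref{mu} yields $1/L\le C\eta\mu_+$, and then $\mu_-\le C\eta\mu_+$.
\end{proof}

\subsection{The linearized equation}\label{S:lin}
The symmetric part of the kernel $\cK$ is
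\begin{equation}\label{sym}
\frac{\cK(x,x')+\cK(x',x)}2=\frac{h^2}{r^4}\big(1+u\tilde u-(u-s)(\tilde u-s)\big).
\end{equation}
The last term has no sign pointwise, but it has one as a quadratic form. The proof combines Crofton's change of variables with the classical hypermetric inequality on the line (see~\cite{DL}).

\begin{lemma}\label{L:crofton}
For all smooth functions $f,g$ on a compact interval $I$,
\[
\iint_{I\times I}\frac{h^2}{r^4}(u-s)(\tilde u-s)(\tilde g-g)^2\,dx\,dx'\le0 .
\]
\end{lemma}

\begin{proof}
Map a pair $x<x'$ to the parameters $(p,q)=(s,f(x)-sx)$ of the line through $z$ and $z'$. The Jacobian is $-(u-s)(\tilde u-s)/h$. By Sard's theorem, almost every line meets the graph over $I$ transversally, at finitely many points $x_1<\dots<x_n$. The signs $e_i=\sign(u(x_i)-p)$ alternate. By the area formula, the integral equals
\[
2\iint\frac{Q(p,q)}{(1+p^2)^2}\,dp\,dq,\qquad Q=\sum_{i<j}e_ie_j\frac{(g_i-g_j)^2}{x_j-x_i},\qquad g_i=g(x_i).
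\]
Let us show that $Q\le0$. Adding a point which tends to $+\infty$, we may assume that $n$ is odd. We may also assume that $\sum e_i=1$. For any real numbers $v_i$, the function $M(v)=\sum_{v_i<v}e_i$ takes integer values, so
\[
\sum_{i<j}e_ie_j|v_i-v_j|=\int M(v)(1-M(v))\,dv\le0 .
\]
Equality holds for $v_i=x_i$, since then $M\in\{0,1\}$. Now take $v_i=g_i-\lambda x_i$ and integrate over $|\lambda|\le A$. For $A$ large,
\[
\int_{-A}^A|v_i-v_j|\,d\lambda=A^2(x_j-x_i)+\frac{(g_i-g_j)^2}{x_j-x_i}.
\]
The terms in $A^2$ cancel, and we are left with $Q\le0$.
\end{proof}

\begin{proposition}\label{P:lin}
There are absolute constants $K\ge1$ and $\eta_*>0$, for which Lemma~\ref{L:steep} holds, with the following property. If $f$ satisfies Assumption~\ref{A} with $\eta=\eta_*$ and $\ell\le1$, and if $|f|\le B$, then
\[
2\int w\,g\,\cL_fg\,dx\le\Big(\frac1{12t}+C(B,L)\log\frac2t\Big)\|g\|_w^2\qquad\text{for all }g\in H^\infty(\R).
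\]
\end{proposition}

\begin{proof}
We use~\eqref{carre}, and we write $C'$ for constants depending on $B$ and $L$.

\smallskip
\emph{Step 1: the term $\cL_f(g^2)$.} Integrating by parts and exchanging $x$ and $x'$,
\[
\pi\int w\,\cL_f(g^2)\,dx=\int g^2\Big(\pv\int\frac h{r^2}\big(w_x(x)+w_x(x')\big)dx'\Big)dx .
\]
For $|h|\le1$ we write $w_x(x')=w_x(x)+O(|h|w(x))$ and use Lemma~\ref{L:vel}. For $|h|\ge1$ we write $h/r^2=1/h+O(B^2|h|^{-3})$ and integrate $w_x(x')/h$ by parts. The inner integral is thus at most $C'\log(2/t)\,w(x)$.

It remains to bound $\iint w(x)\cK(\tilde g-g)^2$ from below.

\smallskip
\emph{Step 2: the region near the diagonal.} Split $w(x)=w_1+w_2$, with $w_1=\min\{w(x),w(x')\}(1-|h|/\ell)_+$. Then
\[
w(x)\min\{1,|h|/\ell\}\le w_2\le w(x)\min\{1,2|h|/\ell\}.
\]
The sets $\{w>\lambda\}$ are intervals. Hence $w_1$ is a superposition, with nonnegative coefficients, of indicator functions of squares $I\times I$. By~\eqref{sym} and Lemma~\ref{L:crofton},
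\[
\iint w_1\cK(\tilde g-g)^2\ge\iint w_1\frac{h^2}{r^4}(1+u\tilde u)(\tilde g-g)^2 .
\]
If $|h|\le\ell$ and $1+u\tilde u<0$, then one of $|u|,|\tilde u|$ exceeds $1$ and the other is at most $\eta$. Therefore
\begin{equation}\label{near}
\iint w_1\cK(\tilde g-g)^2\ge-2\eta\iint_{U_1}w(x)\frac{|u|h^2}{r^4}(\tilde g-g)^2,
\end{equation}
where $U_1=\{|u|\ge1,\ |h|\le\ell,\ u\tilde u<0\}$.

Let $U_2=\{|u|\ge1,\ |h|>\ell\}$. Write $\cK=\cK_0+\cK_1+\cK_2$, with $\cK_j=2uhYr^{-4}\mathbf 1_{U_j}$ for $j=1,2$. By Lemma~\ref{L:steep}, on $U_1$ we have
\[
w_2\cK_1\ge\frac{w(x)}{10NK}\,\frac{|u|h^2}{r^4}.
\]
So $w_2\cK_1$ compensates for~\eqref{near} if $\eta\le1/(20NK)$.

\smallskip
\emph{Step 3: the term $\cK_0$.} Outside $U_1\cup U_2$ we have $|u|<1$ or $us>0$. Hence $\cK_0\ge-2/r^2$ everywhere. We claim that $|h|\les Nr^2/t$ wherever $\cK_0<0$. On $U_1\cup U_2$ this holds because $r\ge t/(20N)$. Elsewhere $\cK_0=\cK$, and $\cK<0$ forces $|\phi|+|\psi|>\pi/2$. Then $|h|/r=\cos\phi\le|\psi|\les Nr/t$ by~\eqref{angle}. It follows that
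\[
w_2\cK_0\ge-Cw(x)\min\Big\{\frac N{t\ell},\frac1{\ell|h|},\frac1{h^2}\Big\}.
\]
Using $(\tilde g-g)^2\le2g^2+2\tilde g^2$, we obtain
\[
\iint w_2\cK_0(\tilde g-g)^2\ge-C\frac{\log(2NK)}{Kt}\|g\|_w^2 .
\]

\emph{Step 4: the term $\cK_2$.} On $U_2$ we have $w_2=w(x)$. Since $\frac12g^2-\tilde g^2\le(\tilde g-g)^2\le2g^2+2\tilde g^2$, we get, when $|u|\ge1$,
\[
\int\cK_2(\tilde g-g)^2dx'\ge|u|(\mu_+-4\mu_-)g^2-2|u|\int_{|h|>\ell}\frac{\tilde g^2}{r^2}\,dx'.
\]
The first term is nonnegative by Lemma~\ref{L:steep}. For the second one, we claim that for each $x'$
\begin{equation}\label{length}
\int_{|h|>\ell}\frac{w(x)|u(x)|}{r^2}\,dx\le\Big(\frac C\ell+C'\log\frac2t\Big)w(x').
\end{equation}
Let $\ell\le\varrho\le L/2$, and truncate $f$ at the heights $y'\pm\varrho$. This does not increase $\beta_L$. On an interval $I$ of length at most $\ell$, the total variation of the truncated function is at most its oscillation plus $2\eta|I|$. Hence Lemma~\ref{L:beta}\,$iii)$ gives
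\[
\int_{r\le\varrho}|u|\,dx\les\varrho\log(2\varrho/\ell).
\]
Set $L_1=\min\{1,L\}$. Summing over dyadic values of $\varrho$, we see that the region $r\le L_1/2$ contributes at most $Cw(x')/\ell$ to~\eqref{length}. The same argument without truncation shows that $\int_I|u|\le C'\log(2/t)$ if $|I|=L_1$. Since $r^{-2}\le C'w(h)$ for $r\ge L_1/2$, this proves~\eqref{length}.

We conclude by choosing $K$ large, and then $\eta_*$ small.
\end{proof}

\section{Proof of the main results}

We obtain the solutions as limits of smooth solutions with mollified data. It is convenient to start each smooth solution at a small time $t_0>0$ adapted to its initial curvature.

\subsection{Uniform estimates}\label{S:unif}
The first estimate does not use~\eqref{osgood}.

\begin{proposition}\label{P:geom}
For all $K\ge1$ and $\eta>0$ there is $\eps>0$ with the following property. Let $L\in(0,\infty]$, and let $f$ be a smooth solution on $[t_0,t_1]$ such that
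\[
0<t_0<t_1\le\eps L,\qquad|\kappa(t_0)|\le1/t_0,\qquad\beta_{2L}(f(t_0))\le\eps .
\]
Then, for all $t\in[t_0,t_1]$, $f(t)$ is $(\eta,Kt)$-monotone, $|\kappa(t)|\le N/t$ and $\beta_L(f(t))\le\eta$.
\end{proposition}

\begin{proof}
We may assume that $\eta\le\nu^2$ and that $K$ is large in terms of $\eta$. By~\eqref{lip}, $\beta_L(f(t))$ is continuous in $t$. So it is enough to argue under the additional hypotheses $|\kappa(t)|\le2N/t$ and $\beta_L(f(t))\le1$.

If $f(t)$ is not $(\eta,Kt)$-monotone, there is an interval of length at most $Kt$ on which $|u|\le\eta$ and $u$ takes both values $\pm\eta$. The corresponding arc has diameter at most $2Kt$. For $\eps$ small, this contradicts Proposition~\ref{P:mono}\,$i)$ with the parameters $2N$, $2K$, $\eta/2$. Proposition~\ref{P:curv} now gives $|\kappa|\le N/t$.

Assume that $\beta_L(f(t))>\eta$. Since $\beta_{Kt}(f(t))\le\eta$, this is due to three points spanning a width $\varrho\in[Kt,L]$. Up to symmetry, and after moving the outer points inward, we get three particles with
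\[
x_1<x_2<x_3\le x_1+\varrho,\qquad y_1=y_3=y_2-\eta\varrho .
\]
By Lemma~\ref{L:vel}, their relative positions have changed by at most $Ct\log(8N\varrho/t)\le\eta\varrho/2$ since time $t_0$. Hence $\beta_{2L}(f(t_0))\ge\eta/4$, which is false for $\eps$ small.
\end{proof}

From now on $K$ and $\eta_*$ are the constants of Proposition~\ref{P:lin}. For $\eta\le\eta_*$, let $\eps(\eta)\le\eta/16$ be such that Proposition~\ref{P:geom} holds. For $d,B>0$, set
\[
\cA(\eps,L,d,B)=\big\{F\in L^2(\R)\;:\;|F|\le B,\ \beta_L(F)\le\eps,\ \cI_d(F)\ge1/(\eps L)\big\}.
\]

\begin{proposition}\label{P:slope}
Given $\eta\le\eta_*$ and $L,d,B$, there is $T>0$, with $T=\infty$ if $L=\infty$, such that the following holds. Let $F\in H^\infty(\R)\cap\cA(\eps(\eta),2L,d,B)$, and let $t_0\in(0,T)$ satisfy $t_0|F_{xx}|\le1$ and $t_0|F_x|\le B$. Then $f(t)=S_{t-t_0}F$ exists on $[t_0,T)$. It satisfies the conclusions of Proposition~\ref{P:geom}, as well as
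\[
\cI_{2Kt}(f(t))\ge\frac1{\eta L},\qquad|u(t)|\le C_1\Big(1+\frac Bt\Big),
\]
where $C_1$ is an absolute constant.
\end{proposition}

\begin{proof}
If $L<\infty$, choose $T\le\eps(\eta)L$ so small that $2KT\le d$ and that, by Lemma~\ref{L:vel}, no particle moves by more than $d/2$. For $h\ge d$ we then have $\omega_{f(t)}(h)\le\omega_F(2h)+h\le2\omega_F(h)+h$. Hence $\cI_{2Kt}(f(t))\ge\cI_d(F)/8\ge1/(\eta L)$. If $L=\infty$ there is nothing to check. Thus Assumption~\ref{A} holds as long as the solution exists.

Let $C_1\ge4$. Suppose that $|u|$ reaches $M=C_1(1+B/t)$ for the first time, say at a point where $u=M$. By~\eqref{Dtheta},
\[
D_tu=\frac2\pi\int\frac{(s-M)(1+Ms)}{(1+s^2)^2}\,\frac{dh}{h^2}.
\]
For $|h|\le\ell$ we have $0<s\le M$, so the integrand is nonpositive. For $|h|>\ell$ we have $|s|\le2B/t\le M/2$. There the numerator is at most $-M^2s/2$ if $s\ge0$, and at most $2M^2|s|$ if $s<0$. By Lemma~\ref{L:steep},
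\[
D_tu\le\frac{M^2}\pi(4\mu_--\mu_+)\le-\frac{cM^2}{t+B}<-\frac{C_1B}{t^2}=\frac{dM}{dt}
\]
if $C_1$ is large. This contradiction proves the bound on $u$. Together with the curvature bound, it controls $f$ in $W^{2,\infty}$. By Lemma~\ref{L:smooth}, the solution exists up to time $T$.
\end{proof}

\subsection{Stability}
The segment between two elements of $\cA$ need not consist of almost monotone functions. We connect them instead through their mollifications.

\begin{proposition}\label{P:stab}
There is an absolute constant $\eps_1\in(0,\eps(\eta_*)]$ with the following property. Given $L,d,B$, there are $T_1>0$ and $C'$ such that, for all $F,G\in H^\infty(\R)\cap\cA(\eps_1,L,d,B)$, the solutions exist on $[0,T_1]$ and
\[
\|S_tF-S_tG\|_w\le C'\|F-G\|_{L^2}^{1/8}\qquad(0\le t\le T_1).
\]
\end{proposition}

\begin{proof}
Let $\cA'=\cA(\eps(\eta_*/8),L/3,d,B)$, which contains $F$ and $G$ if $\eps_1$ is small. Let $T$ be the corresponding time in Proposition~\ref{P:slope}, and set $T_1=\frac12\min\{T,1/K\}$. Below, $\delta$ is small in terms of $L,d,B$.

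\smallskip
\emph{Step 1.} Let $(F^\lambda)_{0\le\lambda\le1}$ be a $C^1$ path in $H^\infty(\R)$, contained in $\cA'$, with $|\partial_x^jF^\lambda|\les B\delta^{-j}$ for $j=1,2$. We claim that, for $t\le T_1$,
\begin{equation}\label{path}
\|S_tF^1-S_tF^0\|_w\le C'\delta^{-1/12}\int_0^1\|\partial_\lambda F^\lambda\|_w\,d\lambda .
\end{equation}
Proposition~\ref{P:slope} applies to $f^\lambda(t)=S_{t-t_0}F^\lambda$, with $\eta=\eta_*/8$ and $t_0=c\delta^2/(1+B)\le T_1$. By Lemma~\ref{L:smooth} and interpolation, $f^\lambda(t)$ is continuous in $\lambda$ with values in $W^{2,\infty}$, uniformly for $t\in[t_0,t_0+T_1]$. Take a fine subdivision of $[0,1]$. Then all convex combinations of two consecutive solutions satisfy Assumption~\ref{A}, with $\eta_*$ and $L/6$. By~\eqref{diff} and Proposition~\ref{P:lin}, the difference $g$ of these solutions obeys $\|g(t)\|_w\le C't_0^{-1/24}\|g(t_0)\|_w$. Summing over the subdivision gives~\eqref{path}.

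\smallskip
\emph{Step 2.} Set $F_\delta=F*\varphi_\delta$. Mollification does not increase $\omega_F$. So $F_\delta\in\cA'$ by Lemma~\ref{L:beta}\,$ii)$, if $\eps_1$ is small. By~\eqref{osc} we have $\|\partial_\delta F_\delta\|_w\le C'\delta^{-2/3}$. Hence~\eqref{path} gives $\|S_tF_\delta-S_tF_{\delta/2}\|_w\le C'\delta^{1/4}$.

Since $F$ is smooth, Proposition~\ref{P:slope} also applies to $F$ and to all the $F_\delta$ with a common $t_0$. By Lemma~\ref{L:smooth}, $S_tF_\delta\to S_tF$ in $L^2$. Summing a geometric series, we get
\[
\|S_tF-S_tF_\delta\|_w\le C'\delta^{1/4},
\]
and similarly for $G$.

\smallskip
\emph{Step 3.} Define $\delta$ by $\delta^2=\|F-G\|_{L^2}$. We may assume that $\delta$ is small, because the solutions are bounded by $B$. Then $|\partial_x(F_\delta-G_\delta)|\les\delta^{1/2}$. By~\eqref{lip}, the segment from $F_\delta$ to $G_\delta$ lies in $\cA(C\eps_1,L/3,d,B)\subset\cA'$. So~\eqref{path} gives $\|S_tF_\delta-S_tG_\delta\|_w\le C'\delta$, and the result follows from Step 2.
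\end{proof}

\subsection{Existence and uniqueness}\label{S:exist}
We prove Theorems~\ref{T1} and~\ref{T2} together, with $L=L'=\infty$ in the second case. The letter $B$ stands for $\sup|f_0|$ in the proof of existence, where we may assume that $f_0\neq0$.

\smallskip
\emph{Existence.} There is $d>0$ such that $f_0\in\cA(\eps_0,L,d,B)$. For small $\delta$, the function $f_0*\varphi_\delta$ belongs to $H^\infty(\R)\cap\cA(C\eps_0,L/3,d,B)$. We fix $\eps_0$ so that $C\eps_0\le\eps(\eps_1)$. Proposition~\ref{P:slope} provides solutions $f_\delta$ on $[t_\delta,T)$, where $t_\delta\to0$ and $T$ depends only on $L,d,B$. They satisfy~\eqref{bounds} and
\[
\beta_{L/6}(f_\delta(t))\le\eps_1,\qquad\|f_\delta(t)\|_{L^2}\le\|f_0\|_{L^2}.
\]
By Lemma~\ref{L:smooth} and the equation, $f_\delta$ and $\partial_tf_\delta$ are bounded in every $H^k$ on compact subintervals of $(0,T)$. A subsequence converges locally uniformly, with all its $x$-derivatives, and we can pass to the limit in~\eqref{Mphi}. The limit is a solution $f\in C^1((0,T);H^\infty(\R))$ with the same bounds.

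By Lemma~\ref{L:vel}, no particle has moved by more than $\varrho=Ct\log(2+NB/t)$ at time $t$. Hence
\[
|f(t,x)-f_0(x)|\le\varrho+\osc_{[x-2\varrho,x+2\varrho]}f_0 ,
\]
and $\|f(t)-f_0\|_w\to0$ as $t\to0$, by~\eqref{osc}. Since $\|f(t)\|_{L^2}\le\|f_0\|_{L^2}$, the convergence holds weakly, and then strongly, in $L^2(\R)$. So $f$ is a regular solution on every compact subinterval of $[0,T)$.

\smallskip
\emph{Uniqueness.} Let $f_1,f_2$ be regular solutions with data $f_0$ which satisfy~\eqref{class}. We may take the same $L'$ for both. By Lemma~\ref{L:beta}\,$iv)$ they are bounded by some constant $B$. We claim that there is $d$ such that $f_j(\tau)\in\cA(\eps_1,L',d,B)$ for all small $\tau>0$.

This is clear if $L'=\infty$. Otherwise, use~\eqref{osgood} to choose $d\le L'/2$ with $\cI_d(f_0)\ge125/(\eps_1L')$. As soon as $\|f_j(\tau)-f_0\|_{L^2}\le d^{3/2}$, Lemma~\ref{L:beta}\,$iv)$ gives
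\[
h+\omega_{f_j(\tau)}(h)\le5\big(h+\omega_{f_0}(h)\big)\qquad\text{for }h\ge d,
\]
which proves the claim.

Apply Proposition~\ref{P:stab} to $f_1(\tau)$ and $f_2(\tau)$, and let $\tau\to0$. We get $f_1=f_2$ for small times, and then for all times by Lemma~\ref{L:smooth}. \qed

\begin{remark}
Passing to the limit, we see that the estimate of Proposition~\ref{P:stab} holds for all data in $\cA(\eps_0,L,d,B)$. This gives continuous dependence on the data.
\end{remark}

\begin{remark}\label{R:AN}
For $f_0\in H^{3/2}(\R)$, it is proved in~\cite{AN3} that~\eqref{M} has a unique solution in the class $X$ defined by $f\in C^0([0,T];H^{3/2})$ and $f_{xx}(1+f_x^2)^{-1/2}\in L^2_{t,x}$. This class contains the solutions of~\cite{AN1}. Let us check that $f$ is our solution. By Remark~\ref{R:beta}, $f$ satisfies~\eqref{class}, and Theorem~\ref{T1} applies to all the $f(\tau)$ with a common time of existence. For almost every $\tau$ we have $\operatorname{arsinh}f_x(\tau)\in H^1$, and so $f(\tau)\in H^2$. The a priori estimates proving~\cite[Theorem 1.1]{CGSV} bound smooth solutions in $H^2$ for a time depending only on the initial $H^2$ norm. Hence our solution with data $f(\tau)$ lies in $L^\infty_tH^2\cap C^0_tL^2\subset X$, and it equals $f(\tau+\cdot)$. So $f$ is a regular solution, and uniqueness applies.
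\end{remark}

\subsection{Optimality}\label{S:opt}
We now prove Theorem~\ref{T3}. Statement $ii)$ follows from $i)$ with $F_j=f(1/j)$. As in~\cite{CCFGL}, we choose a graph with a vertical tangent that the far field turns the wrong way. Our curve is only $C^1$, so we use a barrier in place of analyticity.

\smallskip
\emph{Step 1: the initial data.} Let $X$ be the inverse function of $\omega$, and $y_1=\omega(1)$. By Fubini's theorem, $\int_0^{y_1}X(y)^2y^{-4}dy<\infty$. We regularize $X(y)/y$ by setting
\[
m(y)=\int_0^{y_1}\frac{(y/\tau)^{3/4}}{(1+y/\tau)^{1/2}}\,\frac{X(\tau)}{\tau}\,\frac{d\tau}\tau .
\]
Then $m$ is smooth on $(0,\infty)$, $y^{-1/4}m$ increases, $y^{-3/4}m$ decreases, and $y^2|m''|\les m$. Moreover $m(y)\ge cX(y)/y$ for $y\le y_1/2$. Young's inequality on $((0,\infty),dy/y)$ gives
\begin{equation}\label{m2}
\int_0^\infty\frac{m(y)^2}{y^2}\,dy<\infty,\qquad\text{hence}\qquad\lim_{y\to0}\frac{m(y)^2}y=0 .
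\end{equation}

On a small interval $[-x_*,x_*]$, let $f_0$ be the inverse of $y\mapsto\int_0^ym(|\tau|)\,d\tau$. It is odd, increasing, and concave for $x>0$. We have $X(f_0(x))\les x$, and so $f_0(x)\les\omega(x)$. Extend $f_0$ to an odd compactly supported function, smooth outside the origin, which is close to $-\mathbf 1_{[1,2]}$ in $L^1(x_*,\infty)$. Then $\omega_{f_0}=O(\omega)$ and $\beta_L(f_0)\to0$ as $L\to0$. By~\eqref{m2}, the contribution of $[-x_*,x_*]$ to the integral below tends to zero with $x_*$. We can thus arrange that
\[
\Omega:=-\frac2\pi\int_\R\frac{xf_0(x)}{(x^2+f_0(x)^2)^2}\,dx>0 .
\]
The graph of $f_0$ is a $C^1$ curve. We extend its tangent angle to a continuous compactly supported function $\Theta$ on the plane.

\smallskip
\emph{Step 2: convergence of the tangents.} Assume that, along a subsequence, the lifespans are bounded below. Let $f_j(t)=S_{t-t_j}F_j$, where $t_j\to0$ and $t_j|\partial_x^2F_j|\le1$. By Proposition~\ref{P:geom}, $|\kappa|\le N/t$ up to a time independent of $j$. By Lemma~\ref{L:beta}\,$iv)$, $F_j\to f_0$ uniformly. We claim that, for each $\eta>0$, there are $t_\eta>0$ and $R_\eta$ such that
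\begin{equation}\label{C1}
|f_j(t)-f_0|\le\eta,\qquad|\theta-\Theta|\le\eta\ \text{ on the graph of }f_j(t),
\end{equation}
whenever $t_j\le t\le t_\eta$ and $\sup|F_j-f_0|\le t/R_\eta$.

Indeed, the particles move by $O(t\log(1/t))$, which gives the first inequality. Next, each particle starts within $t/R_\eta$ of a point of the graph of $f_0$. Since this graph is $C^1$, Proposition~\ref{P:mono}\,$ii)$ applies for small $t$, with $\eta/4$ in place of $\eta$ and with $n$ the normal at that point. Hence $|\sin(\theta-\Theta)|\le\eta/2$. As $\theta-\Theta$ is continuous along the graph and vanishes at infinity, \eqref{C1} follows.

\smallskip
\emph{Step 3: the barrier.} Fix a small $a>0$, and let $d\to0$. By~\eqref{C1} we can choose $\tau_d\to0$ and $j=j(d)$ such that $f=f_j$ has the following properties on the time interval $[\tau_d,\tau_d+4m(d)/\Omega]$. First, $f-f_0$ and $\theta-\Theta$ tend to zero uniformly as $d\to0$. In particular, the part $\Gamma(t)$ of the graph where $|x|\le x_*$ and $|y|\le a$ is an increasing arc, parametrized by $y\in[-a,a]$. On this arc,
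\begin{equation}\label{rho}
0<\rho:=1/u=m(|y|)+o(1)\le1 .
\end{equation}
Second, $\rho<m(|y|)+m(d)$ on $\Gamma(\tau_d)$.

Let $z_0(t)$ be the point of $\Gamma(t)$ whose height solves
\[
\dot y_0=\frac1\pi\int\frac{y'-y_0}{|z'-z_0|^2+d^2}\,dx',\qquad y_0(\tau_d)=0 .
\]
We have $\dot y_0=O(\log(1/d))$ and $m(d)=O(d^{1/4})$, so $y_0=o(1)$. Set
\[
\cB(t,y)=2m(R)-\frac\Omega2(t-\tau_d),\qquad R=\sqrt{d^2+(y-y_0(t))^2}.
\]
Initially $\rho<\cB$ on $\Gamma$, while at the final time $\cB(t,y_0)=0<\rho$. So there is a first time at which $\rho=\cB$ at some point $z\in\Gamma$. Since $\cB=2m(|y|)+o(1)$, \eqref{rho} shows that $z\to0$ as $d\to0$. Thus $z$ is an interior point of $\Gamma$, and $\rho$ and $R$ tend to zero there. At this point $D_t(\rho-\cB)\ge0$.

Set $b=\partial_y\cB(t,y)$, so that $|b|\les m(R)/R$. By~\eqref{Dtheta},
\begin{gather*}
\pi D_t(\rho-\cB)=\frac{\pi\Omega}2+\pv\int\Big(J-b\frac Y{r^2}+b\frac{y'-y_0}{|z'-z_0|^2+d^2}\Big)dx',\\
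J=\frac{2(h-\rho Y)(Y+\rho h)}{r^4}.
\end{gather*}
Outside $\Gamma$, the two terms containing $b$ contribute together $O(|b|R)=o(1)$. The contribution of $J$ converges to the integral of $2xf_0/(x^2+f_0^2)^2$ over the corresponding part of the graph of $f_0$. This limit is at most $-\pi\Omega$, because $xf_0\ge0$ near the origin.

For $z'\in\Gamma$, let $R'$ be the value of $R$ at $z'$, so that $dx'\le2m(R')\,dy'$. The quotient $\bar\rho=h/Y$ is the mean of $\rho$ between $y$ and $y'$, and
\[
J=\frac2{r^2}\Big(\bar\rho-\rho-\frac{\bar\rho(\bar\rho-\rho)^2}{1+\bar\rho^2}\Big)\le\frac{2(\bar\rho-\rho)}{r^2}.
\]
For $|Y|\le R/2$, the contact with $\cB$ gives $2(\bar\rho-\rho)\le bY+Cm(R)Y^2/R^2$. So $J-bY/r^2$ contributes at most $Cm(R)^2/R$ there. For $|Y|>R/2$ we have $R'\le3|Y|$ and $\bar\rho\les m(|Y|)$. So $J$ contributes at most $C\int_0^{2a}m^2y^{-2}dy$ there. The remaining terms on $\Gamma$ are bounded by
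\begin{multline*}
|b|\int_\Gamma\Big|\mathbf 1_{|Y|>R/2}\frac Y{r^2}-\frac{y'-y_0}{|z'-z_0|^2+d^2}\Big|\,dx'\\
\les\frac{m(R)}R\int\min\Big\{\frac1{R'},\frac R{(R')^2}\Big\}m(R')\,dy'\les\frac{m(R)^2}R .
\end{multline*}
Letting $d\to0$ and using~\eqref{m2}, we end up with
\[
0\le-\frac{\pi\Omega}2+C\int_0^{2a}\frac{m(y)^2}{y^2}\,dy,
\]
where $C$ does not depend on $a$. This is false for small $a$, and Theorem~\ref{T3} is proved. \qed

\end{document}
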